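\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\bb}{\mathfrak{b}}

\begin{document}

\title[Rellich estimates on big pieces]{Rellich estimates on big pieces for elliptic systems with $t$-independent coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

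\begin{abstract}
We prove that, for every elliptic system in the half-space with complex, bounded, $t$-independent coefficients, the non-tangential estimates of the Neumann and regularity problems hold outside a set of arbitrarily small measure, which does not depend on the solution. As a consequence, the maximal function of the gradient belongs to $L^\epsilon$, and the gradient has boundary values almost everywhere. No symmetry, smallness or De Giorgi--Nash condition is assumed. The proof uses a local $Tb$ argument to show that the coefficients homogenize at most scales.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Let $n,m\geq 1$, put $N=m(n+1)$, and write $X=(x,t)$ for the points of $\R^{n+1}_+$. We call an $N\times N$ matrix $A$ of complex measurable functions \emph{elliptic} if
\begin{equation}\label{ell}
\re A\xi\cdot\overline{\xi}\geq\lambda|\xi|^2\quad(\xi\in\C^N),\qquad |A|\leq\lambda^{-1},
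\end{equation}
and \emph{$t$-independent} if $A=A(x)$. The dot product is bilinear, $\xi=(\xi_\parallel,\xi_\perp)$ is the splitting into $x$ and $t$ components, and $[h]_U$ is the mean of $h$ over $U$. Let $Q(x,r)\subset\R^n$ be the cube with center $x$ and side $r$, and set $R_Q=Q\times(0,\ell(Q))$. A \emph{test function on $R_Q$} is a function which is smooth on $\overline{R_Q}$ and vanishes near the top and the lateral sides. A \emph{solution in $R_Q$} is a weak solution $u\in W^{1,2}(R_Q;\C^m)$ of $\dv A\nabla u=0$. It has a trace $f$ on $Q$, and a conormal derivative $g$, which is the distribution on $Q$ given by
\begin{equation}\label{con}
\langle g,v(\cdot,0)\rangle=\iint_{R_Q}A\nabla u\cdot\nabla v\qquad\text{for all test functions }v.
\end{equation}
We measure the gradient by
$$E(I)=[|\nabla u|^2]_{R_I}^{1/2},\qquad \NN_Q(x)=\sup_{0<r\leq\ell(Q)}E(Q(x,r)).$$
Observe that $\NN_Q$ controls the non-tangential maximal function $\widetilde N(\nabla u)$ of Kenig and Pipher \cite{KP}, truncated at a height comparable to $\ell(Q)$.

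The Neumann and regularity problems ask for $L^p$ bounds for $\widetilde N(\nabla u)$ in terms of $g$ alone, or of $\nabla_xf$ alone. Hofmann's local $Tb$ theorem \cite{H}, which builds on \cite{Ch} and \cite{AHMTT}, was used for this purpose in \cite{AAAHK}, to bound layer potentials. The layer potentials are now known to be bounded on $L^2$ for all $t$-independent systems \cite{R}. This controls $\widetilde N(\nabla u)$ by $g$ and $\nabla_xf$ together. To dispense with one of the two requires a Rellich estimate. In $L^2$, such estimates are known for Hermitian, block and constant matrices, and for their small $L^\infty$ perturbations \cite{JK,KP,AHLMT,FJK,AAAHK,AAM}, but they fail in general \cite{KKPT,KR}. For one equation with real coefficients, the regularity problem is solvable for some $p>1$ \cite{HKMP1,HKMP2}, and so is the Neumann problem if $n=1$ \cite{KR}. The Rellich estimate needed for the Neumann problem in higher dimensions was left open in \cite{HKMP2}, and Mourgoglou \cite{M} has recently shown that this problem may be unsolvable in every $L^p$.

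Our main result is that the failure is always confined to a small set.

\begin{theorem}\label{t1}
Let $A$ be elliptic and $t$-independent, and let $\frac{2n}{n+1}<p<\infty$. There are positive constants $C,\beta,\epsilon$, depending only on $n,m,\lambda,p$, with the following property. For every cube $Q$ and every $\eta\in(0,1)$, there is a set $F\subseteq Q$, determined by $A$, $Q$ and $\eta$, with $|Q\setminus F|\leq\eta|Q|$, such that the following holds for all solutions $u$ in $R_{4Q}$. Let $d$ denote either $g$ or $\nabla_xf$, suppose that $d\in L^p(4Q)$, and set
$$\BB=E(4Q)+[|d|^p]_{4Q}^{1/p}.$$
Then
\begin{enumerate}
\item[(i)] \quad $\big(|Q|^{-1}\int_F\NN_Q^p\big)^{1/p}\leq C\eta^{-\beta}\,\BB$;
\item[(ii)] \quad $[\NN_Q^\epsilon]_Q^{1/\epsilon}\leq C\,\BB$;
\item[(iii)] \quad for a.e.\ $x\in Q$ there is $\xi(x)\in\C^N$ such that
$$\lim_{r\to0}\,[|\nabla u-\xi(x)|^2]_{R_{Q(x,r)}}=0.$$
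Moreover, $-(A(x)\xi(x))_\perp=g(x)$ if $d=g$, and $\xi(x)_\parallel=\nabla_xf(x)$ if $d=\nabla_xf$.
\end{enumerate}
\end{theorem}

For example, let $u$ be the finite energy solution in $\R^{n+1}_+$ with Neumann datum $g\in L^p(Q)$ of mean zero, or with Dirichlet datum $f\in W^{1,p}_0(Q)$. The Lax--Milgram and Sobolev inequalities bound $E(4Q)$, and the averages over all larger boxes, by $C[|d|^p]_Q^{1/p}$. Hence
$$\|\xi\|_{L^p(F)}+\|\widetilde N(\nabla u)\|_{L^p(F)}\leq C\eta^{-\beta}\|d\|_{L^p}.$$
These are the Rellich and solvability estimates, restricted to $F$. To our knowledge, even the almost everywhere finiteness of $\NN_Q$ is new, both for general complex coefficients and for the Neumann problem with real non-symmetric coefficients when $n\geq2$. Part (ii) may be compared with Lin's $W^{2,\epsilon}$ estimate for non-divergence equations \cite{L}.

The method also applies to $t$-dependent coefficients. Say that $\mu\geq0$ has \emph{Carleson norm} at most $\cc$ if $\iint_{R_P}\mu^2\,dX/t\leq\cc|P|$ for all cubes $P$. The \emph{Dahlberg--Kenig--Pipher (DKP) norm} of $A$ is the Carleson norm of $\osc_{B(X,t/2)}A$.

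\begin{theorem}\label{t2}
Let $A$ be elliptic.
\begin{enumerate}
\item[(a)] Suppose that $A$ has finite DKP norm, or that $\sup_{B(X,t/2)}|A-A_0|$ has finite Carleson norm for some $t$-independent $A_0$ satisfying \eqref{ell}. Then (i) and (ii) of Theorem~\ref{t1} hold, with constants which depend also on that norm.
\item[(b)] Suppose that $A$ is $t$-independent with small BMO norm, or that $A$ has small DKP norm, the smallness depending on $n,m,\lambda$. Then every finite energy solution in $\R^{n+1}_+$ satisfies
$$\|\widetilde N(\nabla u)\|_2\leq C\min\big(\|g\|_2,\|\nabla_xf\|_2\big).$$
\end{enumerate}
\end{theorem}

For one real equation, the DKP case of (b) is due to Dindo\v s, Pipher and Rule \cite{DPR}. When the DKP norm is large, the $L^p$ Neumann problem is solvable for real equations in the plane \cite{DHP}, but not in general \cite{M}. The following quantitative variant of the failure found in \cite{M} shows that the exponent in (ii) must depend on the ellipticity.

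\begin{proposition}\label{sharp}
Let $n\geq2$, $m=1$ and $\epsilon>0$. There is $\lambda>0$ such that no constant $C$ makes (ii), with $d=g$, valid for all real $t$-independent matrices satisfying \eqref{ell}.
\end{proposition}

The proof of Theorem~\ref{t1} has two parts. We show that, on each Whitney box, $A$ acts on gradients of solutions like a constant matrix, with errors satisfying a Carleson condition. Here we use a stopping time argument of local $Tb$ type, with the sectorial decomposition from the solution of the Kato problem \cite{AHLMT}. We combine it with Tartar's oscillating test functions \cite{MT}, and we measure fluxes in a negative norm as in \cite{AKM}. It follows that the averages of the unknown half of the Cauchy data form a martingale whose increments are a Carleson sequence times the local energy, up to terms involving the datum. We control the energy by a compactness argument in the spirit of \cite{AL}. We then cut the martingale into pieces on which the Carleson sequence is small, as is customary for BMO martingales \cite{K}. For real equations, Carleson estimates for the approximation of Green functions by affine functions appear in \cite{DLM}, and periodic homogenization in Whitney boxes appears in \cite{DGQM}.

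\section{Preliminaries}\label{s2}

We write $\D_k$ for the dyadic cubes of side $r_k=2^{-k}$, $\MM$ for the Hardy--Littlewood maximal operator, and $A^{\tr}$ for the transpose of $A$, which also satisfies \eqref{ell}. The \emph{Cauchy data} of a solution are $V=(g,\nabla_xf)$. Constants depend only on $n,m,\lambda,p$ unless we say otherwise.

Fix $q$ with $\frac{2n}{n+1}<q<p$. Suppose that $z\in W^{1,2}(R_{2I})$ has trace $f$, and that $\iint(A\nabla z-H)\cdot\nabla v=\langle g,v(\cdot,0)\rangle$ for all test functions $v$. With $d=g$ or $d=\nabla_xf$, the boundary Caccioppoli inequality reads
\begin{equation}\label{cacc}
[|\nabla z|^2]_{R_I}^{1/2}\leq C\Big(\ell(I)^{-1}\big[|z-[f]_{2I}|^2\big]_{R_{2I}}^{1/2}+[|H|^2]_{R_{2I}}^{1/2}+[|d|^q]_{2I}^{1/q}\Big).
\end{equation}
The usual proof applies. In the first case one uses that traces of $W^{1,2}$ functions lie in $L^{q'}$. In the second one subtracts an extension of $f-[f]_{2I}$, using $W^{1,q}(2I)\subset H^{1/2}(2I)$.

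Let $\mathcal A$ be the compact set of constant matrices $B$ with $\re B\xi\cdot\overline\xi\geq\lambda|\xi|^2$ and $|B|\leq C_*$. The constant $C_*=C_*(n,m,\lambda)\geq\lambda^{-1}$ will be determined in Section~\ref{s4}. We need three classical facts, which hold uniformly for $B\in\mathcal A$.

First, the map $\xi\mapsto(-(B\xi)_\perp,\xi_\parallel)$ is an isomorphism of $\C^N$. It sends the gradient of a smooth solution at a boundary point to its Cauchy data.

Second, if $w$ is a solution for $B$ in $R_I$, with $g=0$ or $\nabla_xf=0$, then
\begin{equation}\label{reg}
\ell(I)\,|\nabla^2w|\leq C\,[|\nabla w|^2]_{R_I}^{1/2}\qquad\text{in }R_{\frac34I}.
\end{equation}

Third, at each frequency $\omega\neq0$, the Fourier transform in $x$ turns the system into an ordinary differential system in $t$ without imaginary characteristic roots. By the Lax--Milgram lemma, it has exactly one decaying solution with a prescribed initial value. Thus the \emph{$B$-extension} $v$ of a boundary function $h$ is given by $\widehat v(\omega,t)=e^{-tS(\omega)}\widehat h(\omega)$, and its conormal derivative is a Fourier multiplier $\Lambda(D)h$. The matrices $S$ and $\Lambda$ are smooth and homogeneous of degree one for $\omega\neq0$, and $|e^{-tS(\omega)}|\leq Ce^{-ct|\omega|}$. The energy identity gives $\re\Lambda(\omega)z\cdot\overline z\geq\lambda|\omega||z|^2$, so $\Lambda(\omega)$ is invertible.

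Let $\Delta_i$, $i\in\mathbb Z$, be smooth Littlewood--Paley operators, with real even symbols supported where $|\omega|\approx2^i$, such that $\sum\Delta_i^2=I$. Set
$$s_k(d)=\sum_i2^{-|i-k|}\MM(\Delta_id).$$
By the Fefferman--Stein and Littlewood--Paley inequalities (see \cite{St}),
\begin{equation}\label{lp}
\Big\|\Big(\sum_ks_k(d)^2\Big)^{1/2}\Big\|_p\leq C\|d\|_p.
\end{equation}

\begin{lemma}\label{mol}
Let $\psi$ be supported in $y+[-r_k,r_k]^n$, with $\int\psi=0$ and $|\nabla^l\psi|\leq C_lr_k^{-n-l}$ for all $l$. Let $\mu$ be a matrix symbol, smooth and homogeneous of degree zero for $\omega\neq0$. Put $h=\mu(D)\psi$, and let $v$ be the $B$-extension of $h$, where $B\in\mathcal A$. Then
\begin{align}
|\nabla^lv(X)|&\leq Cr_k\big(r_k+|X-(y,0)|\big)^{-n-1-l},&&0\leq l\leq3,\label{mola}\\
\Big|\int d\cdot h\Big|&\leq Cs_k(d)(x),&&|x-y|_\infty\leq r_k.\label{molb}
\end{align}
Here $C$ depends also on finitely many of the $C_l$, and of the derivatives of $\mu$ on the unit sphere.
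\end{lemma}

\begin{proof}
We may take $k=0$ and $y=0$. Then $\widehat\psi$ is a Schwartz function which vanishes at the origin. Integration by parts in $\omega$ gives
$$|\nabla^l\Delta_iv(X)|+|\nabla^l\Delta_i^2v(X)|\leq
\begin{cases}C2^{i(n+1+l)}(1+2^i|X|)^{-n-5},&i\leq0,\\ C2^{-i}(1+|X|)^{-n-5},&i>0.\end{cases}$$
Summing in $i$ gives \eqref{mola}. The case $l=0$, $t=0$ gives \eqref{molb}, since $\int d\cdot h=\sum_i\int\Delta_id\cdot\Delta_ih$.
\end{proof}

For a cube $I$, let $\|G\|_{H^{-1}(I)}$ be the supremum of $|\int G\cdot\chi|$ over $\chi\in C_0^\infty(I)$ with $\|\nabla\chi\|_2\leq1$. We shall use the scale invariant inequality of Ne\v cas,
\begin{equation}\label{nec}
\|\phi-[\phi]_I\|_{L^2(I)}\leq C\|\nabla\phi\|_{H^{-1}(I)},
\end{equation}
and the following square function estimate.

\begin{lemma}\label{sq}
For $G\in L^2(\R^n)$,
$$\sum_{J\ \mathrm{dyadic}}\ell(J)^{-2}\|G-[G]_J\|_{H^{-1}(3J)}^2\leq C\|G\|_2^2.$$
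\end{lemma}

\begin{proof}
Let $\|G\|_{(k)}^2$ be the part of the sum with $J\in\D_k$, and put $G_j=\Delta_j^2G$. By Young's inequality, it is enough to show that $\|G_j\|_{(k)}\leq C2^{-|j-k|/2}\|G_j\|_2$. If $j\leq k$, Poincar\'e's inequality gives $\|G_j\|_{(k)}\leq Cr_k\|\nabla G_j\|_2$, which suffices.

If $j>k$, write $G_j=\dv w$, with $2^j\|w\|_2+\|\nabla w\|_2\leq C\|G_j\|_2$. Then $\|G_j\|_{H^{-1}(3J)}\leq\|w\|_{L^2(3J)}$. By the divergence theorem and the trace inequality,
$$|J|\,|[G_j]_J|^2\leq Cr_k^{-1}\int_{\partial J}|w|^2\leq C\int_J\big(r_k^{-2}|w|^2+r_k^{-1}|w||\nabla w|\big).$$
Summing over $J\in\D_k$, we get $\|G_j\|_{(k)}^2\leq C2^{k-j}\|G_j\|_2^2$.
\end{proof}

We now isolate the property of the coefficients on which the proof rests. For dyadic $J$, let $W_J=2J\times(\ell(J)/2,2\ell(J))$. Two dyadic cubes are \emph{neighbors} if their closures meet and their sides differ by a factor of at most two.

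\begin{definition}\label{hom}
An elliptic matrix $A$ \emph{homogenizes with constant $\cc$} if there are matrices $A_J\in\mathcal A$ and numbers $\gamma_J\geq0$, indexed by the dyadic cubes, such that
\begin{enumerate}
\item[(H1)] $\sum_{J\subseteq P}\gamma_J^2|J|\leq\cc|P|$ for every dyadic cube $P$;
\item[(H2)] $|A_J-A_{J'}|\leq\gamma_J+\gamma_{J'}$ whenever $J$ and $J'$ are neighbors;
\item[(H3)] if $U\subseteq W_J$ is open and convex, $u\in W^{1,2}(U)$ solves $\dv A\nabla u=0$, and $h\in C_0^\infty(U;\C^N)$, then
$$\Big|\iint(A-A_J)\nabla u\cdot h\Big|\leq\gamma_J|W_J|^{1/2}\|\nabla u\|_{L^2(U)}\sum_{l=0}^2\ell(J)^l\|\nabla^lh\|_\infty.$$
\end{enumerate}
\end{definition}

Although (H3) is an interior estimate, it can be summed up to the boundary. For dyadic $K$, put
$$\alpha_K^2=\ell(K)^{-n-1}\sum_{J\subseteq17K}\ell(J)^{n+1}\gamma_J^2.$$

\begin{lemma}\label{box}
Suppose that $A$ homogenizes with constant $\cc$. Then the following hold, with $C$ independent of $\cc$.
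\begin{enumerate}
\item[(a)] $\sum_{K\subseteq P}\alpha_K^2|K|\leq C\cc|P|$ for every dyadic cube $P$.
\item[(b)] $|A_K-A_{K'}|\leq C\alpha_K$ if $K'\subseteq3K$ and $\ell(K')=\ell(K)/2$.
\item[(c)] If $I\subseteq5K$ is a cube of side $4\ell(K)$, $u$ is a solution in $R_I$, and $v$ is a test function on $R_I$, then
$$\Big|\iint(A-A_K)\nabla u\cdot\nabla v\Big|\leq C\alpha_KE(I)\sum_{l=1}^3\ell(I)^{n+l}\|\nabla^lv\|_\infty.$$
\end{enumerate}
\end{lemma}

\begin{proof}
For fixed $J$, the sum of $\ell(J)/\ell(K)$ over all $K$ with $J\subseteq17K$ is bounded. Thus (a) follows from (H1).

A dyadic $J\subseteq17K$ with $\ell(J)\geq\ell(K)/2$ has $\gamma_J\leq C\alpha_K$, and it is joined to $K$ by a chain of at most $C$ neighbors of the same kind. So $|A_J-A_K|\leq C\alpha_K$, which proves (b). For smaller $J\subseteq17K$, we pass through the ancestors of $J$ and use Cauchy--Schwarz:
$$\big(\gamma_J+|A_J-A_K|\big)^2\leq C\alpha_K^2+C\sum_{J'\supseteq J,\ \ell(J')\leq\ell(K)}\big(\ell(J')/\ell(J)\big)^{1/2}\gamma_{J'}^2.$$
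Multiplying by $|W_J|\approx|J|\ell(J)$ and summing first over $J\subseteq J'$, we find
\begin{equation}\label{sumW}
\sum_{J\subseteq17K}|W_J|\big(\gamma_J+|A_J-A_K|\big)^2\leq C\alpha_K^2\,\ell(K)^{n+1}.
\end{equation}
Take a partition of unity $\theta_J\in C_0^\infty(W_J)$ of $\R^{n+1}_+$, with $|\nabla^l\theta_J|\leq C_l\ell(J)^{-l}$. If $W_J$ meets $R_I$, then $J\subseteq17K$. Write $A-A_K=(A-A_J)+(A_J-A_K)$, and apply (H3) with $U=W_J\cap R_I$ and $h=\theta_J\nabla v$. Since the $W_J$ have bounded overlap, Cauchy--Schwarz and \eqref{sumW} give (c).
\end{proof}

\section{Proof of Theorem~\ref{t1}, (i) and (ii) (Estimates on big pieces)}\label{s3}

By translation and dilation, we may assume that $Q=(-\frac12,\frac12)^n$. In this section, $t$-independence is used only through the next proposition, whose proof we postpone to Section~\ref{s4}. Set
$$\bb=\sup_P\big[|A-[A]_P|^2\big]_P^{1/2}\leq C,$$
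the supremum being over all cubes. This is the BMO norm of $A$.

\begin{proposition}\label{Tb}
Every elliptic $t$-independent matrix homogenizes with constant $C\bb^2$.
\end{proposition}

For the rest of the section, $A$ is any elliptic matrix which homogenizes with constant $\cc>0$. The constants are independent of $\cc$ until the last step, in which we choose $F$.

The Cauchy data are only distributions, so we replace dyadic averages by smooth averages along a random walk. Let $Z_1,Z_2,\dots$ be independent random vectors with a common smooth density, which is positive on $(-1,1)^n$ and zero elsewhere. Put
$$x_0=0,\qquad x_k=\sum_{j=1}^kr_jZ_j,\qquad x_\infty=\lim_kx_k,$$
and let $\mathcal F_k$ be the $\sigma$-algebra generated by $Z_1,\dots,Z_k$. The density $\Phi$ of $x_\infty$ is smooth, supported in $[-1,1]^n$, and bounded below on $Q$. Given $\mathcal F_k$, the density of $x_\infty$ is $\Phi_k=r_k^{-n}\Phi((\cdot-x_k)/r_k)$. Hence $\EE(\Phi_{k+1}\mid\mathcal F_k)=\Phi_k$, and
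$$M_k=\langle V,\Phi_k\rangle$$
is a martingale.

Let $Q_k=Q(x_k,4r_k)$, and let $K_k\in\D_k$ contain $x_k$. Then
$$Q_0=4Q,\qquad Q_{k+1}\subseteq Q_k\subseteq5K_k,\qquad K_{k+1}\subseteq3K_k,\qquad x_\infty\in3K_k.$$
We abbreviate $A_k=A_{K_k}$, $\alpha_k=\alpha_{K_k}$, $E_k=E(Q_k)$, and we set
$$E_k^*=\max_{j\leq k}E_j,\qquad a_k=\sum_{j=0}^k2^{j-k}\alpha_j.$$
All of these are $\mathcal F_k$-measurable. We have
\begin{equation}\label{triv}
E_{k+1}\leq2^{(n+1)/2}E_k,\qquad|M_k|\leq CE_k,\qquad\NN_Q(x_\infty)\leq CE_\infty^*.
\end{equation}
For the second bound, test \eqref{con} with $\Phi_k$ times a cut-off in $t$, and use the trace and Poincar\'e inequalities. The third holds because $Q(x_\infty,2r_k)\subseteq Q_k$.

Subtracting a constant from $u$, we may assume that
$$\|u\|_{L^2(R_{4Q})}+\|f\|_{L^2(4Q)}\leq CE_0.$$
Fix a real test function $\chi$ on $R_{4Q}$ which equals $1$ on $[-\frac32,\frac32]^n\times[0,\frac32]$, and denote its boundary values also by $\chi$. Put $\tilde d=\chi g$ if $d=g$, and $\tilde d=\nabla_x(\chi f)$ if $d=\nabla_xf$. Then $\|\tilde d\|_p\leq C\BB$. Define the random variables
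$$s_k=s_k(\tilde d)(x_\infty),\qquad D^*=\MM\big(|d|^q1_{4Q}\big)(x_\infty)^{1/q}.$$
Since $\Phi$ is bounded and $q<p$, \eqref{lp} and the maximal theorem give
\begin{equation}\label{data}
\Big\|\Big(\sum_ks_k^2\Big)^{1/2}\Big\|_p+\|D^*\|_p\leq C\BB.
\end{equation}
Norms of random variables are taken on the probability space.

We need two lemmas, each valid for every path of the walk.

\begin{lemma}\label{inc}
For all $k\geq0$,
$$|M_{k+1}-M_k|\leq C\big(s_k+r_kE_0+a_kE_k^*\big).$$
\end{lemma}

\begin{lemma}\label{size}
There are an integer $k_0\geq1$ and $\delta_0>0$ such that, whenever $\alpha_k\leq\delta_0$,
$$E_{k+k_0}\leq\tfrac12E_k+C\big(|M_{k+k_0}|+D^*\big).$$
\end{lemma}

We first deduce (i) and (ii) from them. Let $\sigma\leq\tau$ be bounded stopping times such that $\alpha_k\leq\delta_0$ for $\sigma\leq k<\tau$. We bound $E_k$ by \eqref{triv} if $k<\sigma+k_0$, and by Lemma~\ref{size} if $\sigma+k_0\leq k\leq\tau$. After absorbing $\frac12E_\tau^*$, and using $|M_\sigma|\leq CE_\sigma$, we obtain
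$$E_\tau^*\leq C\Big(E_\sigma^*+\max_{\sigma\leq k\leq\tau}|M_k-M_\sigma|+D^*\Big).$$
The Burkholder--Davis--Gundy inequality, Lemma~\ref{inc} and \eqref{data} now yield
\begin{equation}\label{main}
\|E_\tau^*\|_p\leq C_0\Big(\|E_\sigma^*\|_p+\BB+\Big\|\Big(\sum_{\sigma\leq k<\tau}a_k^2(E_k^*)^2\Big)^{1/2}\Big\|_p\Big).
\end{equation}
All terms are finite, by \eqref{triv}.

Fix $\delta=\min(\delta_0,1/(2C_0))$, and define stopping times, possibly infinite, by
$$\sigma_0=0,\qquad\tau_l=\inf\Big\{k\geq\sigma_l:\sum_{j=\sigma_l}^ka_j^2>\delta^2\Big\},\qquad\sigma_{l+1}=\tau_l+1.$$
For $\sigma_l\leq k<\tau_l$ we have $\alpha_k\leq a_k\leq\delta$. We may therefore apply \eqref{main} with $\sigma=\sigma_l\wedge T$ and $\tau=\tau_l\wedge T$, where $T$ is an integer. The last term contributes at most $C_0\delta\|E_\tau^*\|_p$, and can be absorbed. One more step costs a fixed factor, by \eqref{triv}. Hence
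$$\|E^*_{\sigma_{l+1}\wedge T}\|_p\leq C\big(\|E^*_{\sigma_l\wedge T}\|_p+\BB\big).$$
Iterating, and letting $T\to\infty$, we obtain
\begin{equation}\label{iter}
\|E^*_{\sigma_l}\|_p\leq C_1^{\,l+1}\BB,\qquad l\geq0.
\end{equation}

Now define
$$\mathcal S(x)=\sum_{K:\ \ell(K)\leq1,\ x\in3K}\alpha_K^2.$$
This function depends only on the coefficients. Each $3K$ is a union of $3^n$ dyadic cubes of side $\ell(K)$. So, by Lemma~\ref{box}(a), $\mathcal S=\sum_Pc_P1_P$ for a Carleson sequence $\{c_P\}$ of norm at most $C\cc$. The John--Nirenberg lemma for Carleson sequences gives
$$|\{x\in Q:\mathcal S(x)>s\}|\leq Ce^{-cs/\cc}.$$
We choose $s=C\cc\log(2/\eta)$, with $C$ so large that
$$F=\{x\in Q:\mathcal S(x)\leq s\}$$
satisfies $|Q\setminus F|\leq\eta$.

By Young's inequality, $\sum a_k^2\leq4\sum\alpha_k^2\leq4\mathcal S(x_\infty)$. On the other hand, if $l\geq1$ and $\sigma_l<\infty$, then $\sum a_k^2>l\delta^2$. Taking $l=\lfloor4s/\delta^2\rfloor+1$, we see that $\sigma_l=\infty$ whenever $x_\infty\in F$. Since $\Phi$ is bounded below on $Q$, \eqref{triv} and \eqref{iter} give
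$$\|\NN_Q\|_{L^p(F)}\leq C\|1_F(x_\infty)\NN_Q(x_\infty)\|_p\leq C\|E^*_{\sigma_l}\|_p\leq C\eta^{-\beta}\BB,$$
where now $C$ and $\beta$ depend also on an upper bound for $\cc$. This is (i).

For $y>1$, Chebyshev's inequality then gives
$$|\{x\in Q:\NN_Q(x)>y\BB\}|\leq\eta+C\eta^{-\beta p}y^{-p}.$$
Choosing $\eta=y^{-p/(1+\beta p)}$, we obtain (ii) for every $\epsilon<p/(1+\beta p)$.

It remains to prove the two lemmas.

\begin{proof}[Proof of Lemma~\ref{inc}]
We have $M_{k+1}-M_k=\langle V,\Phi_{k+1}-\Phi_k\rangle$. Let $\psi=(\Phi_{k+1}-\Phi_k)e$, where $e\in\C^m$ is a unit vector. We must bound $\langle g,\psi\rangle$ and $\langle\partial_if,\psi\rangle$, $1\leq i\leq n$. The function $\psi$ satisfies the hypotheses of Lemma~\ref{mol} with $y=x_k$, and it is supported in $[-1,1]^n$, where $\tilde d=d$. So the components which belong to $d$ are bounded by $Cs_k$, by \eqref{molb} with $\mu=I$.

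For the other components, let $B=A_k^{\tr}$, and let $\Lambda$ be the corresponding symbol. We claim that, for $h=\mu(D)\psi$ as in Lemma~\ref{mol},
\begin{equation}\label{dtn}
\Big|\langle g,\chi h\rangle-\int\chi f\cdot\Lambda(D)h\Big|\leq C\big(r_kE_0+a_kE_k^*\big).
\end{equation}
Let $v$ be the $B$-extension of $h$. By \eqref{con},
$$\langle g,\chi h\rangle=\iint A_k\nabla u\cdot\nabla(\chi v)+\iint(A-A_k)\nabla u\cdot\nabla(\chi v)\equiv\mathrm I+\mathrm{II}.$$
On the support of $\nabla\chi$ we have $|v|+|\nabla v|\leq Cr_k$, by \eqref{mola}. Therefore
$$\mathrm I=\iint\nabla(\chi u)\cdot B\nabla v+O(r_kE_0)=\int\chi f\cdot\Lambda(D)h+O(r_kE_0).$$

To treat II, put $\chi_j(x,t)=\chi((x-x_j)/r_j,t/r_j)$, and write $\chi v=\sum_{j=0}^kv_j$, where $v_k=\chi_kv$, and $v_j=(\chi_j-\chi_{j+1})v$ for $j<k$. Each $v_j$ is a test function on $R_{Q_j}$. For $j<k$ it vanishes within distance $r_j/4$ of $(x_k,0)$. So \eqref{mola} gives $|\nabla^lv_j|\leq Cr_kr_j^{-n-1-l}$, for $l\leq3$ and all $j\leq k$. By parts (b) and (c) of Lemma~\ref{box},
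$$|\mathrm{II}|\leq C\sum_{j=0}^k2^{j-k}\big(\alpha_j+|A_j-A_k|\big)E_j\leq CE_k^*\sum_{j=0}^k2^{j-k}\sum_{i=j}^k\alpha_i\leq Ca_kE_k^*.$$
This proves \eqref{dtn}.

If $d=g$, we take $h=\Lambda(D)^{-1}\partial_i\psi$. The second term in \eqref{dtn} is then $-\langle\partial_if,\psi\rangle$. The first is $\int\tilde d\cdot h$, which is bounded by $Cs_k$.

If $d=\nabla_xf$, we take $h=\psi$, so that the first term is $\langle g,\psi\rangle$. Write $\Lambda(D)=\sum_i\partial_i\mu_i(D)$, with $\mu_i$ homogeneous of degree zero. The second term equals $-\sum_i\int\partial_i(\chi f)\cdot\mu_i(D)\psi$, which is bounded by $Cs_k$.

In both cases the symbols have uniformly bounded derivatives on the unit sphere, because $\mathcal A$ is compact. The lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{size}]
We shall use only \eqref{ell} and Lemma~\ref{box}(c) for $I=Q_k$, so we may rescale to $k=0$. Since $x_\infty\in Q_k$, it suffices to prove the estimate with $[|d|^q]_{Q_0}^{1/q}$ in place of $D^*$. Fix $k_0\geq4$, to be chosen below, and put $r=r_{k_0}$.

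Suppose that no $\delta_0$ and $C$ work. By normalization and \eqref{triv}, there is then a sequence of matrices $A^i$, solutions $u^i$ of mean zero, and paths, such that
$$E_0^i=1,\qquad E^i_{k_0}>\tfrac12,\qquad\alpha_0^i+|M^i_{k_0}|+\|d^i\|_{L^q(Q_0)}\to0.$$
Passing to a subsequence, we may assume that $d^i$ is always of the same type, that $A_0^i\to B\in\mathcal A$, and that $x^i_{k_0}\to y\in[-1,1]^n$. We may also assume that $u^i\to w$ weakly in $W^{1,2}(R_{Q_0})$, so that $u^i$ and its trace converge strongly in $L^2$.

By Lemma~\ref{box}(c), for every test function $v$,
$$\langle g^i,v(\cdot,0)\rangle=\iint A^i\nabla u^i\cdot\nabla v\longrightarrow\iint B\nabla w\cdot\nabla v.$$
Thus $w$ is a solution for $B$, and the Cauchy data of $u^i$ converge as distributions to the Cauchy data $V_w$ of $w$. In particular, the datum of $w$ vanishes. By \eqref{reg}, $|\nabla^2w|\leq C$ in $R_{3Q}$.

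Since $M^i_{k_0}\to0$, the integral of $V_w$ against the probability density $r^{-n}\Phi((\cdot-y)/r)$ is zero. Hence $|V_w(y)|\leq Cr$. It follows that $|\nabla w(y,0)|\leq Cr$, and so $|\nabla w|\leq Cr$ in $R_{Q(y,8r)}$.

Apply \eqref{cacc} to $u^i$, with $I=Q(x^i_{k_0},4r)$, and let $i\to\infty$. We obtain $\limsup E^i_{k_0}\leq C_2r$, where $C_2$ does not depend on $k_0$. This is a contradiction if $k_0$ is chosen so that $C_2r<\frac12$.
\end{proof}

\section{Proof of Proposition~\ref{Tb} (The local $Tb$ argument)}\label{s4}

We may assume that $\bb>0$. Functions of $x$ will be regarded as $t$-independent functions of $X$, so that their gradients have no $t$ component.

Let $J$ be dyadic, and put $\ell=\ell(J)$. A triple $(\xi,\phi,\zeta)\in\C^N\times W^{1,2}(3J;\C^m)\times\C^N$ is \emph{admissible} if
$$G=A^{\tr}(\xi+\nabla\phi)\quad\text{satisfies}\quad\dv_xG_\parallel=0\ \text{ in }3J.$$
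Define
$$\Gamma_J(\xi)^2=\inf\ \frac1{\ell^2|J|}\Big(\|\phi\|^2_{L^2(3J)}+\|G-\zeta\|^2_{H^{-1}(3J)}\Big),\qquad\Gamma_J=\max_{|\xi|=1}\Gamma_J(\xi),$$
where the infimum is over the admissible triples with first entry $\xi$.

For any cube $P$ and any $\xi$, the Lax--Milgram lemma gives $\phi\in W_0^{1,2}(P)$ such that $G=A^{\tr}(\xi+\nabla\phi)$ satisfies $\dv_xG_\parallel=0$ in $P$. The equation for $\phi$ is unchanged if a constant is subtracted from $A^{\tr}\xi$, so
\begin{equation}\label{corr}
\|\nabla\phi\|_{L^2(P)}+\big\|G-[A]_P^{\tr}\xi\big\|_{L^2(P)}\leq C\bb\,|\xi|\,|P|^{1/2}.
\end{equation}
Taking $P=3J$, we see that $\Gamma_J\leq C\bb$.

The admissible triples form a vector space. Thus $\Gamma_J(\xi)$ is the distance, in a Hilbert space, from a linear function of $\xi$ to a fixed subspace, and $\Gamma_J(\cdot)^2$ is a Hermitian form. If $\xi_J$ is a unit eigenvector for its largest eigenvalue, then
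\begin{equation}\label{eig}
\Gamma_J(\xi)\geq\Gamma_J\,|\xi\cdot\overline{\xi_J}|\qquad\text{for all }\xi\in\C^N.
\end{equation}

\begin{lemma}\label{carl}
For every dyadic cube $P$, we have $\sum_{J\subseteq P}\Gamma_J^2|J|\leq C\bb^2|P|$.
\end{lemma}

\begin{proof}
Fix a unit vector $\xi$, take $\phi$ and $G$ as in \eqref{corr}, and put $b_P=\xi+\nabla\phi$. Then $[b_P]_P=\xi$ and $\|b_P\|_{L^2(P)}\leq C|P|^{1/2}$.

Suppose that $3J\subseteq P$. Subtracting an affine function from $\phi$, we obtain $\phi_J$ with mean zero on $3J$ and $\nabla\phi_J=b_P-[b_P]_J$. The triple $([b_P]_J,\phi_J,[G]_J)$ is admissible for $J$. By \eqref{nec},
$$\Gamma_J([b_P]_J)^2|J|\leq C\ell(J)^{-2}\Big(\|b_P-[b_P]_J\|^2_{H^{-1}(3J)}+\|G-[G]_J\|^2_{H^{-1}(3J)}\Big).$$
Apply Lemma~\ref{sq} to $(b_P-\xi)1_P$ and to $(G-[A]_P^{\tr}\xi)1_P$. By \eqref{corr},
\begin{equation}\label{test}
\sum_{J:\ 3J\subseteq P}\Gamma_J([b_P]_J)^2|J|\leq C\bb^2|P|.
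\end{equation}

Let $L>1$, and let $\{P_j\}$ be the maximal dyadic subcubes of $P$ for which
$$\re\,[b_P]_{P_j}\cdot\overline\xi<\tfrac12\qquad\text{or}\qquad|[b_P]_{P_j}|>L.$$
The cubes of the second kind have total measure at most $CL^{-2}|P|$. With $O=P\setminus\bigcup P_j$, Cauchy--Schwarz gives
$$|P|=\re\int_Pb_P\cdot\overline\xi\leq\tfrac12|P|+CL^{-1}|P|+C|P|^{1/2}|O|^{1/2}.$$
We fix $L$ large, depending only on $n,m,\lambda$. Then $\sum|P_j|\leq(1-\kappa)|P|$, for some $\kappa=\kappa(n,m,\lambda)>0$.

Let $\mathcal D_\xi$ be the family of dyadic $J$ with $|\xi_J-\xi|\leq1/(4L)$. If $J\in\mathcal D_\xi$ lies in $P$, but in none of the $P_j$, then $|[b_P]_J\cdot\overline{\xi_J}|\geq\frac14$. So $\Gamma_J\leq4\Gamma_J([b_P]_J)$, by \eqref{eig}. The cubes $J\subseteq P$ with $3J\not\subseteq P$ have total measure at most $C|P|$, and for these we use $\Gamma_J\leq C\bb$. By \eqref{test}, therefore,
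$$\sum_{\substack{J\in\mathcal D_\xi,\ J\subseteq P\\ J\not\subseteq P_j\text{ for all }j}}\Gamma_J^2|J|\leq C\bb^2|P|.$$
Repeat the construction in each $P_j$, with the same $\xi$, and iterate. The measures of the successive generations decay geometrically, so the sum over all $J\in\mathcal D_\xi$ contained in $P$ is at most $C\kappa^{-1}\bb^2|P|$. Finally, we let $\xi$ run through a finite $1/(4L)$-net of the unit sphere.
\end{proof}

We now construct the matrices $A_J$. Put $\gamma_J=\Gamma_J+\bb\min(\ell,\ell^{-1})$. These numbers are bounded, and they satisfy (H1) with $\cc=C\bb^2$. Since $\gamma_J>\Gamma_J$, we can choose, for each vector $\xi$ of the standard basis, an admissible triple for which the quantity inside the infimum is at most $\gamma_J^2$. Extend this choice linearly, and write $\zeta=\widetilde A_J^{\tr}\xi$. For $|\xi|=1$, we then have
\begin{equation}\label{small}
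\|\phi\|_{L^2(3J)}+\|G-\zeta\|_{H^{-1}(3J)}\leq C\gamma_J\,\ell\,|J|^{1/2},
\end{equation}
and so, by the interior Caccioppoli inequality,
\begin{equation}\label{grad}
\|\xi+\nabla\phi\|_{L^2(2J)}\leq C|J|^{1/2}.
\end{equation}

Let $\theta\in C_0^\infty(J)$ be non-negative, with $\int\theta=1$ and $|\nabla\theta|\leq C\ell^{-n-1}$. By \eqref{small},
$$\int\theta G=\zeta+O(\gamma_J),\qquad\int\theta(\xi+\nabla\phi)=\xi+O(\gamma_J).$$
In particular, $|\widetilde A_J|\leq C$. Testing the equation with $\theta\overline\phi$, and using \eqref{small} and \eqref{grad}, we also get $\int\theta G\cdot\nabla\overline\phi=O(\gamma_J)$. Hence
$$\re\zeta\cdot\overline\xi+C\gamma_J\geq\re\int\theta G\cdot\overline{(\xi+\nabla\phi)}\geq\lambda\Big|\int\theta(\xi+\nabla\phi)\Big|^2\geq\lambda-C\gamma_J.$$
Thus, for a suitable $C$, the matrix $A_J=\widetilde A_J+C\gamma_JI$ satisfies the lower bound in \eqref{ell}. It is bounded by a constant depending only on $n,m,\lambda$, and we take $C_*$ to be at least this constant. It remains to verify (H2) and (H3), with $\widetilde A_J$ in place of $A_J$ and $C\gamma_J$ in place of $\gamma_J$.

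Let $J'$ be a neighbor of $J$ with $\ell(J')\leq\ell$, so that $J'\subseteq3J$. Let $\phi',G',\zeta'$ correspond to $J'$ and to the same unit vector $\xi$. Then $\phi-\phi'$ solves a homogeneous elliptic system in $J'$. By Caccioppoli's inequality and \eqref{small},
$$\|G-G'\|_{L^2(\frac12J')}\leq C(\gamma_J+\gamma_{J'})|J|^{1/2}.$$
Integrating against a bump function on $\frac12J'$, and using \eqref{small} again, we find $|\zeta-\zeta'|\leq C(\gamma_J+\gamma_{J'})$. This is (H2).

To prove (H3), it suffices to consider a field $h\xi$, where $h\in C_0^\infty(U)$ is scalar and $|\xi|=1$. We may assume that $[u]_U=0$. We have
\begin{equation}\label{tartar}
(A-\widetilde A_J)\nabla u\cdot\xi=\nabla u\cdot(G-\zeta)-A\nabla u\cdot\nabla\phi.
\end{equation}
Since $G$ is independent of $t$, the field $G-\zeta$ is divergence free in $U$. So is $A\nabla u$. Multiplying \eqref{tartar} by $h$ and integrating by parts, we obtain
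$$\iint h\,(A-\widetilde A_J)\nabla u\cdot\xi=-\iint(G-\zeta)\cdot(u\otimes\nabla h)+\iint A\nabla u\cdot(\phi\otimes\nabla h).$$
We estimate the first integral for each fixed $t$, by the duality between $H^{-1}(3J)$ and $W_0^{1,2}(3J)$. We estimate the second by Cauchy--Schwarz. By \eqref{small}, the sum is at most
$$C\gamma_J\,\ell\,|W_J|^{1/2}\Big(\|\nabla u\|_{L^2(U)}\|\nabla h\|_\infty+\|u\|_{L^2(U)}\|\nabla^2h\|_\infty\Big).$$
As $U$ is convex, $\|u\|_{L^2(U)}\leq C\ell\|\nabla u\|_{L^2(U)}$. This proves (H3), and with it Proposition~\ref{Tb}.

\section{Proof of Theorem~\ref{t1}, (iii) (Boundary values)}\label{s5}

We keep the notation of Section~\ref{s3}, with $A$ independent of $t$. Since $\mathcal S$ is finite almost everywhere, almost surely $\sigma_l=\infty$ for some $l$. By \eqref{triv} and \eqref{iter}, each stopped martingale $M_{k\wedge\sigma_l}$ is bounded in $L^p$. Hence, almost surely, $M_k$ has a limit $M_\infty$, and $E_\infty^*<\infty$. Also, almost surely, $x=x_\infty$ is a Lebesgue point of $A$ in the $L^2$ sense, and of $d$ in the $L^q$ sense. Since $\Phi>0$ on $Q$, it is enough to prove (iii) at the endpoint $x\in Q$ of such a path.

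Let $\xi\in\C^N$ be determined by $(-(A(x)\xi)_\perp,\xi_\parallel)=M_\infty$, and let $w_0$ be the linear function with gradient $\xi$. The components of $M_\infty$ which belong to the datum equal $d(x)$, so $\xi$ satisfies the asserted boundary condition. Set
$$u_k(Y)=r_k^{-1}\big(u((x,0)+r_kY)-[f]_{Q(x,r_k)}\big),\qquad A^{(k)}=A(x+r_k\,\cdot).$$
For each $\rho>0$ and all large $k$, the mean of $|\nabla u_k|^2$ over $R_{Q(0,\rho)}$ is at most $\NN_Q(x)^2$. So every subsequence has a further subsequence which converges to some $w$, weakly in $W^{1,2}$ on each box, and strongly in $L^2$ together with the traces. The limit obeys the same bound for all $\rho$.

Since $A^{(k)}\to A(x)$ in $L^2_{\mathrm{loc}}$, the function $w$ is a solution for the constant matrix $A(x)$, and the Cauchy data converge as distributions. The datum of $w$ is therefore the constant $d(x)$, which is also the datum of $w_0$. Applying \eqref{reg} to $w-w_0$ on larger and larger boxes, we see that $w$ is affine.

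Now $M_k$ is the pairing of the Cauchy data of $u_k$ with $\Phi(\cdot-y_k)$, where the points $y_k=(x_k-x)/r_k$ are bounded. So the constant Cauchy data of $w$ equal $M_\infty$. The trace of $w$ has mean zero on $Q(0,1)$, and hence $w=w_0$.

Thus the whole sequence $z_k=u_k-w_0$ tends to zero in $L^2$ on each box, together with its traces. We apply \eqref{cacc} to $z_k$, with matrix $A^{(k)}$, with $H=(A(x)-A^{(k)})\xi$, and with datum $d(x+r_k\,\cdot)-d(x)$. The right hand side tends to zero, so $\nabla u_k\to\xi$ in $L^2(R_{Q(0,1)})$. This is the limit in (iii) along $r=r_k$, and intermediate values of $r$ cost only a constant factor. The proof of Theorem~\ref{t1} is complete.

\section{Proofs of Theorem~\ref{t2} and Proposition~\ref{sharp} (Extensions and sharpness)}\label{s6}

\begin{proof}[Proof of Theorem~\ref{t2}]
The hypotheses are invariant under translations in $x$ and under dilations. By Section~\ref{s3}, part (a) will follow once we know that $A$ homogenizes.

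In the DKP case, take $A_J=[A]_{W_J}$ and $\gamma_J=C\osc_{W_J}A$. Then (H3) is immediate, and (H2) holds because the Whitney boxes of neighbors overlap. Covering $W_J$ by a bounded number of overlapping balls, we obtain (H1), with $\cc$ at most a constant times the DKP norm.

In the other case, take the matrices $A_J$ and the admissible triples which Section~\ref{s4} provides for $A_0$. Then \eqref{tartar} holds with the additional term $(A-A_0)\nabla u\cdot(\xi+\nabla\phi)$ on the right. By \eqref{grad}, (H3) remains true once we add $C\sup_{W_J}|A-A_0|$ to $\gamma_J$. This preserves (H2), and also (H1) with a larger constant. Part (a) follows.

In part (b), $A$ homogenizes with a small constant $\cc$, by Proposition~\ref{Tb} or by what we have just shown. Take $p=2$. By Lemma~\ref{box}(a), $\alpha_k^2\leq C\cc\leq\delta_0^2$ for all $k$, so \eqref{main} holds with $\sigma=0$ and $\tau=T$. Given $\mathcal F_j$, the point $x_\infty$ has density $\Phi_j$, and $x_\infty\in3K_k$ for all $k$. So the same lemma gives $\EE(\sum_{k\geq j}\alpha_k^2\mid\mathcal F_j)\leq C\cc$. The same bound holds for the $a_k$, because
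$$\sum_{k\geq j}a_k^2\leq C\sum_{k\geq j}\alpha_k^2+C\sup_k\alpha_k^2.$$
With $E^*_{-1}=0$, it follows that
$$\EE\sum_{k<T}a_k^2(E_k^*)^2\leq\EE\sum_{j<T}\big((E_j^*)^2-(E_{j-1}^*)^2\big)\sum_{k\geq j}a_k^2\leq C\cc\,\EE(E_T^*)^2.$$
For small $\cc$, the last term of \eqref{main} is therefore absorbed, and $\|E_\infty^*\|_2\leq C\BB$. After rescaling, this says that, for every cube $Q$,
$$\|\NN_Q\|_{L^2(Q)}\leq C\|d\|_{L^2(4Q)}+C\ell(Q)^{-1/2}\|\nabla u\|_{L^2(R_{4Q})}.$$
Letting $Q$ increase to $\R^n$, we obtain (b).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{sharp}]
For a divergence free field $b\in C_0^\infty(\R^n;\R^n)$, let
$$A\xi=(\xi_\parallel+b\,\xi_\perp,\ \xi_\perp-b\cdot\xi_\parallel).$$
This matrix satisfies \eqref{ell} with $\lambda^{-1}=1+\|b\|_\infty$, and $\dv A\nabla=\Delta$. The Poisson extension $u$ of a real $f\in C_0^\infty$ has conormal derivative $g=|D|f+b\cdot\nabla f$. Moreover, $\|\nabla u\|_2^2=\int gf$ and $\NN_Q\geq|\nabla f|$.

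Let $Q=(-\frac12,\frac12)^n$, and fix $\kappa\geq2$ with $\kappa^\epsilon>5$. It is enough to construct $b_k$, $f_k$, open sets $U_k\subseteq Q$, and indices $i_k\in\{1,2\}$, such that
$$\|b_k\|_\infty\leq C\kappa,\qquad\|g_k\|_\infty+\|f_k\|_1\leq C,\qquad|U_k|\geq5^{-k},$$
and such that, on $U_k$,
$$b_k=0,\qquad|\partial_{i_k}f_k|>\max\big(\kappa^k,|\partial_{3-i_k}f_k|\big).$$
Indeed, $\BB$ then stays bounded, while $\int_Q\NN_Q^\epsilon\geq(\kappa^\epsilon/5)^k\to\infty$.

Let $\Theta\geq0$ be smooth and $2\pi$-periodic, vanishing on $[0,\pi]$ but not identically. Let $w$ be the periodic function of mean zero with $|D|w=-\Theta'$. Then $w'=|D|\Theta$, which is strictly negative on $[0,\pi]$. We normalize $\Theta$ so that $w'\leq-2$ there.

We start with $b_0=0$, $U_0=Q$, $i_0=1$, and any $f_0\in C_0^\infty$ equal to $2x_1$ on $Q$. Here subscripts on $x$ denote coordinates. Suppose that step $k$ is complete, and by symmetry that $i_k=1$. Choose $\chi\in C_0^\infty(U_k)$, with $0\leq\chi\leq1$, which equals $1$ on an open set $U'$ of measure at least $|U_k|/2$. For large $\nu$, put
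\begin{align*}
b_{k+1}&=b_k+\kappa\nu^{-1}(\partial_2,-\partial_1,0,\dots,0)\big(\chi\,\Theta(\nu x_2)\big),\\
f_{k+1}&=f_k+\kappa\nu^{-1}\chi\,(\partial_1f_k)\,w(\nu x_2).
\end{align*}
Up to errors which are uniformly $O(1/\nu)$,
\begin{align*}
b_{k+1}-b_k&=\kappa\chi\,\Theta'(\nu x_2)\,e_1,\\
\nabla(f_{k+1}-f_k)&=\kappa\chi\,(\partial_1f_k)\,w'(\nu x_2)\,e_2,\\
|D|(f_{k+1}-f_k)&=-\kappa\chi\,(\partial_1f_k)\,\Theta'(\nu x_2).
\end{align*}
For the last line, expand $w$ in a Fourier series, and use $\big||\omega+\nu je_2|-\nu|j|\big|\leq|\omega|$.

Since $b_k=0$ on the support of $\chi$, it follows that $\|g_{k+1}-g_k\|_\infty=O(1/\nu)$, and that $\|b_{k+1}\|_\infty\leq\max(\|b_k\|_\infty,\kappa\|\Theta'\|_\infty+1)$. We take $\nu$ so large that
$$\|g_{k+1}-g_k\|_\infty+\|f_{k+1}-f_k\|_1\leq2^{-k}.$$
Let $U_{k+1}$ be the part of $U'$ where $\nu x_2\in(0,\pi)$ modulo $2\pi$. For large $\nu$, we have $|U_{k+1}|\geq|U_k|/5$. On $U_{k+1}$, we have $b_{k+1}=0$, $\partial_1f_{k+1}=\partial_1f_k+O(1/\nu)$, and
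$$|\partial_2f_{k+1}|\geq(2\kappa-1)|\partial_1f_k|-O(1/\nu)>\kappa|\partial_1f_k|.$$
So the induction continues with $i_{k+1}=2$.
\end{proof}

\end{document}
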